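\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{para}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\coh}{{\rm H}}
\newcommand{\IH}{{\rm IH}}
\newcommand{\gp}{^{\rm gp}}
\DeclareMathOperator{\gr}{Gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\IC}{IC}
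\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\kernel}{Ker}

\begin{document}

\title{Limits of Hodge structures without a family:\\
the decomposition theorem over a log point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a projective log smooth variety over an arbitrary fs log point.
Such a variety need not be a fiber of any family of smooth varieties.
We construct a complex on the affine toric variety of the log point which
plays the role of the direct image of the missing family, and prove that it
satisfies the decomposition theorem and the relative hard Lefschetz theorem.
The weight filtration of every summand is the monodromy weight filtration.
As consequences we obtain the local invariant cycle theorem for projective
vertical log smooth morphisms over any fs base, and a Clemens--Schmid sequence
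in several variables for semistable log varieties.
Smoothability, saturatedness and exactness are not assumed.
\end{abstract}

\noindent
2020 {\itshape Mathematics Subject Classification}.
Primary 14D07; Secondary 14A21, 32S35.\\
{\itshape Key words and phrases}.
log smooth morphism, decomposition theorem, local invariant cycle theorem,
monodromy weight filtration.

\section{Introduction}

\begin{para}
\label{setting}
Let $P$ be a sharp fs monoid of rank $k$ and $B=\spec\bC[P]$.
We write $T\subset B$ for the open torus and $0\in B$ for the fixed point.
With the induced log structure, $0$ is the {\itshape log point} $s_P$.
The basic case is $P=\bN^k$, $B=\bA^k$.
Let
\[
f:X\longrightarrow s_P
\]
be a projective log smooth morphism of fs log schemes, of relative
dimension $n$. The central fiber of a projective semistable morphism to
a polydisc is an example. In general $X$ extends to a log smooth family over
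$B$ only locally, and the local extensions do not glue. This happens already
for normal crossing surfaces \cite{PP}.
The problem is to decide how much of the Hodge theory of degenerations holds
for $X$ itself.
\end{para}

\begin{para}
\label{classical}
When $X$ is the central fiber of a projective semistable morphism
$\mathcal X\to\Delta^k$, that theory has two parts.
\begin{itemize}
\item[(a)]
The cohomology of a nearby fiber carries a limiting mixed Hodge structure.
Its weight filtration is the monodromy weight filtration of every positive
combination of the monodromy logarithms $N_1,\dots,N_k$ \cite{Schmid,CK}.
\item[(b)]
The direct image of $\bQ_{\mathcal X}$ is a sum of shifted intersection
complexes on the coordinate strata \cite{BBD,SaitoMHP}. Hence every class
killed by all $N_i$ comes from $\coh^*(X)$. More generally, the local
intersection cohomology of $(N_1,\dots,N_k)$ in the sense of \cite{CKS,KK}
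is a direct summand of $\coh^*(X)$.
\end{itemize}
Part (a) describes the limit, and part (b) relates it to the singular fiber.
For $k=1$, (b) gives the Clemens--Schmid sequence \cite{Clemens}.
Its consequences for $k\ge2$ are worked out by Kerr and Laza \cite[\S10]{KL}.
\end{para}

\begin{para}
For semistable morphisms, Fujisawa \cite{Fujisawa} proved that the weight
filtrations built from the strata of $X$ are the monodromy weight filtrations,
which answered a question of Green and Griffiths \cite{GG}.
Part (a) was then established without a family: over bases of log rank one by
Fujisawa and Nakayama \cite{FN1}, building on \cite{Steenbrink}, and for
semistable log varieties of any log rank in \cite{Fujisawa2,FN2}.

For $k=1$, the Clemens--Schmid sequence of a normal crossing log variety can
be read off from the weight spectral sequence; see \cite{GN,Steenbrink,GG}.
For $k\ge2$, the proofs of (b) known to us apply the decomposition theorem to
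the total space $\mathcal X$, and so they say nothing when $\mathcal X$ does
not exist.
\end{para}

\begin{para}
\label{main in intro}
In this article we prove (b) for every $f$ as in \ref{setting}.
The local extensions of $X$ have toric singularities. Their intersection
complexes restrict to a complex $\cI_X$ on $X$, defined in \ref{log IC}.
We have $\cI_X=\bQ_X$ if the local extensions are smooth or simplicial,
for instance if $f$ is semistable.

We construct a complex $\cK(f)$ on $B$ and prove the following in
Theorem \ref{main}.
\begin{itemize}
\item[(i)]
The stalk of $\cK(f)$ at $0$ is $R\Gamma(X,\cI_X)$.
If $f$ is vertical, the cohomology sheaves of $\cK(f)$ on $T$ are the local
systems $R^qf^{\log}_*\bQ$.
\item[(ii)]
There are local systems $V_O^q$ on the $T$-orbits $O\subset B$ such that
\[
\cK(f)\simeq\bigoplus_{O,q}\IC(V_O^q)[-q].
\]
\item[(iii)]
If $O$ has codimension $c$, an ample class induces isomorphisms
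$V_O^{n+c-j}\simeq V_O^{n+c+j}$.
\item[(iv)]
Each $V_O^q$ underlies an admissible variation of mixed Hodge structure whose
weight filtration is the monodromy weight filtration centered at $q$.
\end{itemize}

It follows that the {\itshape local invariant cycle theorem} holds over any
base: for a projective vertical log smooth morphism $f:X\to S$ of fs log
schemes over $\bC$, the natural map
\[
R^qf_*\cI_X\longrightarrow\tau_*R^qf^{\log}_*\bQ
\]
is surjective, where $\tau:S^{\log}\to S$ is the Kato--Nakayama space
(Corollary \ref{invariant cycles}).
For a semistable $X$ over $s_{\bN^k}$ we obtain an exact sequence of mixed
Hodge structures
\[
\coh_{2n+2k-m}(X)(-n-k)\longrightarrow\coh^m(X)\longrightarrow
\bigoplus_{O\ne\{0\}}\bigoplus_p\IH^p(V_O^{m-p})\longrightarrow0
\]
(Corollary \ref{CS}), which is the Clemens--Schmid sequence in several
variables. The decomposition also extends to varieties with arbitrary
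torus-equivariant local models (Corollary \ref{general models}).
\end{para}

\begin{para}
We outline the proof.
By Olsson \cite{Olsson}, $X$ is smooth over the central fiber of an algebraic
stack $\cA\to B$. We apply a weighted form of Verdier's specialization
\cite{Verdier} to the intersection complex of $\cA$. The result can be pulled
back to $X\times B$, and $\cK(f)$ is its direct image on $B$.
Saito's theory then gives hard Lefschetz and the perverse splitting.

The specialized complex is not pure, so the decomposition by supports does not
follow from this. It rests on two further steps.
First, the construction commutes with restriction to the orbit closures of
$B$. We prove this with the rounding theorem of Nakayama and Ogus \cite{NO}.
For a non-exact $f$ the properness of $X$ is used here.
Second, a quotient supported on a toric divisor satisfies two opposite bounds
on its monodromy weights. The polarization is therefore non-degenerate on it,
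and it splits off. This use of weights is in the spirit of the treatment of
intersection forms by de Cataldo and Migliorini \cite{dCM}.

We work over $\bC$ and with projective $X$ only; the method says nothing about
positive or mixed characteristic. The Hodge filtrations in (iv) are attached
to an auxiliary cocharacter of $T$, and we do not compare them for different
cocharacters.
\end{para}

\begin{para}
Section \ref{preliminaries} collects facts on mixed Hodge modules with a
nilpotent endomorphism. Section \ref{log smooth} recalls what we need from log
geometry. The complex $\cK(f)$ is constructed in Section \ref{construction}.
Its stalks are computed in Section \ref{proper case}, which is purely
topological. Section \ref{projective case} contains the argument with weights.
The main theorem and its corollaries are proved in Section \ref{main result}.
\end{para}

\subsection*{Notation}

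\begin{para}
Schemes and algebraic stacks are of finite type over $\bC$ unless otherwise
stated. Sheaves are sheaves of $\bQ$-vector spaces for the classical topology.
A constructible complex on a stack is a cartesian complex on a smooth
hypercover. Mixed Hodge modules \cite{SaitoMHM} satisfy smooth descent, and so
they are defined on stacks \cite{Achar,Tubach}. A smooth pull-back of relative
dimension $d$ is shifted by $[d]$ and raises weights by $d$.
The nearby cycle functor $\psi_s$ is taken without shift and includes all
eigenvalues of the monodromy.
\end{para}

\begin{para}
For a local system $V$ on an orbit $O\subset B$, the intersection complex
$\IC(V)$ on $\overline O$ is normalized so that it restricts to $V$ in
degree $0$. We set $\IH^p(V)=\coh^p(\IC(V)_0)$.
A {\itshape monomial} is an element of $P$, regarded as a function on $B$.
\end{para}

\begin{para}
For an fs log scheme $Y$, we write $\tau:Y^{\log}\to Y$ for the
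Kato--Nakayama space \cite{KN}. The map $\tau$ is proper, and its formation
commutes with strict base change. We have
\[
B^{\log}=T_c\times B_{\ge0},\qquad
T_c=\Hom(P\gp,S^1)=s_P^{\log},\qquad B_{\ge0}=\Hom(P,\bR_{\ge0}).
\]
The torus $T$ is open in $B^{\log}$, and $\arg:T\to T_c$ is the projection.
A morphism $f:X\to S$ is {\itshape vertical} if the cokernel of
$f^*M_S\to M_X$ is a sheaf of groups.
\end{para}

\section{Preliminaries}
\label{preliminaries}

\begin{defn}
Let $M$ be a mixed Hodge module with a morphism $N:M\to M(-1)$, and let
$w\in\bZ$. Consider the morphisms
\[
N^j:\gr^W_{w+j}M\longrightarrow(\gr^W_{w-j}M)(-j),\qquad j\ge0.
\]
We say that $M$ is {\itshape Lefschetz of center $w$} if they are all
isomorphisms, and that $M$ has {\itshape center at most $w$} if they are all
injective.

A {\itshape polarization} of a Lefschetz module of center $w$ is a self-duality
$S:M\simeq\bD M(-w)$ for which $N$ is skew, such that $S(\cdot,N^j\cdot)$
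polarizes the primitive part $\kernel N^{j+1}\subset\gr^W_{w+j}M$ for every
$j\ge0$. The signs are those used for nearby cycles in
\cite[5.2.10]{SaitoMHP}.
Morphisms and subobjects are always required to be compatible with $N$.
\end{defn}

\begin{lem}
\label{linear algebra}
\begin{itemize}
\item[{\rm(1)}]
A Lefschetz module of center $v\le w$ has center at most $w$.
Having center at most $w$ is preserved by subobjects and extensions.
\item[{\rm(2)}]
Let $\varphi:M\to M'$ be a morphism of Lefschetz modules of centers $w$ and
$w'$. If $w'=w$, its kernel and cokernel are Lefschetz of center $w$.
If $w'<w$, then $\varphi=0$.
\item[{\rm(3)}]
Let $M$ be a polarized Lefschetz module of center $w$, and let $M'\subset M$
be a subobject such that $M/M'$ has center at most $w$.
Then $M'$ is Lefschetz of center $w$, the polarization is non-degenerate on
$M'$, and $M=M'\oplus M'^{\perp}$.
\end{itemize}
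\end{lem}
\begin{proof}
We use throughout that $\gr^W$ is exact and faithful.

(1) If $M$ is Lefschetz of center $v$, then $N^{w-v+j}$ is injective on
$\gr^W_{w+j}M$, and hence so is $N^j$. The second assertion is clear.

(2) The first assertion follows from the snake lemma. Suppose $w'<w$.
The primitive part of $\gr^W_{w+j}M$ is killed by $N^{j+1}$, while $N^{j+1}$
is injective on $\gr^W_{w+j}M'$. So $\gr^W\varphi$ vanishes on the primitive
parts, and these generate $\gr^WM$ under $N$.

(3) The maps $N^j$ for $M/M'$ are surjective because those for $M$ are.
They are injective by assumption. Thus $M/M'$ is Lefschetz of center $w$, and
so is $M'$ by (2). The primitive parts of $\gr^WM'$ are submodules of those of
$\gr^WM$. A polarization of a pure Hodge module restricts to a polarization of
any submodule. By the Lefschetz decomposition, the morphism
$M'\to\bD M'(-w)$ induced by $S$ is therefore an isomorphism on $\gr^W$.
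Hence it is an isomorphism.
\end{proof}

\begin{prop}[Saito]
\label{Saito}
Let $p:Y\to B$ be a projective morphism, $\ell$ the class of a relatively
ample line bundle, and $M$ a polarized Lefschetz module of center $w$ on $Y$.
Then $\coh^rp_*M$ is a polarizable Lefschetz module of center $w+r$, and
$\ell^r:\coh^{-r}p_*M\to\coh^rp_*M(r)$ is an isomorphism for $r\ge0$.
\end{prop}
\begin{proof}
This is the argument of \cite[5.3.4]{SaitoMHP}, which we recall.
The weight spectral sequence $E_1^{-i,r+i}=\coh^rp_*\gr^W_iM$ degenerates at
$E_2$, with $E_2^{-i,r+i}=\gr^W_{r+i}\coh^rp_*M$.
By the direct image theorem \cite[5.3.1]{SaitoMHP}, the $E_1$-term with the
operators $N,\ell$ and the induced pairing is a polarized bigraded Lefschetz
module. The differential $d_1$ commutes with $N$ and $\ell$ and is compatible
with the pairing. The cohomology of such a module is again a polarized
bigraded Lefschetz module \cite[4.2.2]{SaitoMHP} (see also \cite[\S4]{GN}).
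This gives both Lefschetz properties. The decomposition with respect to $\ell$
gives a polarization of each $\coh^rp_*M$.
\end{proof}

\begin{lem}
\label{supports}
Let $M$ be a mixed Hodge module on $B$, constructible with respect to the
orbits. Suppose that for every monomial $g$ there is a decomposition
$M=M'\oplus M''$, where $M''$ is supported on $\{g=0\}$ and $M'$ has no
non-zero subobject or quotient supported there.
Then $M$ is a direct sum of intermediate extensions of admissible variations
of mixed Hodge structure on the orbits.
\end{lem}
\begin{proof}
There are no non-zero morphisms between objects of the two kinds. So the
decomposition for $g$ is preserved by all endomorphisms, and passes to direct
summands. Applying this to generators $g_1,\dots,g_m$ of $P$ gives
$M=\bigoplus_{J\subset\{1,\dots,m\}}M_J$. Here $M_J$ is supported on
$\bigcap_{j\in J}\{g_j=0\}$, and has no non-zero subobject or quotient
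supported on $\{g_i=0\}$ for $i\notin J$.
A simple object has irreducible support, so $M_J$ has none supported on the
union of these divisors either. Thus $M_J$ is the intermediate extension of
its restriction to the set where exactly the $g_j$ with $j\in J$ vanish.
That set is empty or a single orbit. A mixed Hodge module with locally
constant cohomology on a smooth variety is an admissible variation
\cite[3.27]{SaitoMHM}.
\end{proof}

\section{Log smooth morphisms}
\label{log smooth}

\begin{defn}
Let $f:X\to s_P$ be log smooth of relative dimension $n$.
A {\itshape model} of $f$ consists of a log smooth morphism $t:\cA\to B$ from
an fs log algebraic stack and a strict smooth $s_P$-morphism
\[
a:X\longrightarrow\cA_0=\cA\times_Bs_P .
\]
\end{defn}

\begin{para}
\label{strata}
By Kato's structure theorem \cite[3.5]{Kato}, $t$ is given smooth locally by a
dominant toric morphism. The torus orbits define a stratification of $\cA$.
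The open part $j:\cA^\circ\hookrightarrow\cA$ is the locus where the log
structure is trivial. Each stratum lies over a single orbit $O\subset B$.

Let $\cA_1$ be the normalization of the closure of a stratum over $O$, with
the log structure defined by the complement of that stratum.
We have $\overline O=\spec\bC[F]$ for a face $F\subset P$. The morphism
$\cA_1\to\overline O$ is again locally a dominant toric morphism, hence log
smooth. Therefore $\cA_1$ is a model of
\[
X_1=X\times_{\cA_0}(\cA_1)_0\longrightarrow s_F,
\]
where the product is that of the underlying stacks and $X_1$ has the log
structure pulled back from $\cA_1$. The scheme $X_1$ is finite over $X$.
\end{para}

\begin{para}
\label{canonical model}
Models always exist. Let $\mathcal Tor_S$ be Olsson's stack of fs log
structures over $S$. It is algebraic and locally of finite type, and its
formation commutes with strict base change. A morphism $X\to S$ is log smooth
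if and only if $X\to\mathcal Tor_S$ is smooth \cite[1.1, 4.6]{Olsson}.
The stack $\mathcal Tor_{[B/T]}$ has a representable \'etale cover by the
stacks $[\spec\bC[Q]/\spec\bC[Q\gp]]$ attached to homomorphisms $P\to Q$ of
sharp fs monoids \cite[5.25]{Olsson}.

Let $\cB\subset\mathcal Tor_{[B/T]}$ be the smallest open substack containing
the image of $X$. It has finitely many points, and the stabilizer of each is
an extension of a finite group by a torus. Then
\[
\cA=\cB\times_{[B/T]}B
\]
is a model of $f$, which we call {\itshape canonical}. It has dimension $k$,
and $a$ has relative dimension $n$. Its strata are the preimages of the points
of $\cB$. If $f$ is vertical, so is $t$, and $\cA^\circ=t^{-1}(T)$.
\end{para}

\begin{para}
\label{log IC}
An fs log scheme $Y$ has a tautological morphism to $\mathcal Tor_{\bC}$.
We define $\cI_Y$ as the pull-back of the intersection complex of
$\mathcal Tor_{\bC}$, normalized to be $\bQ$ on the open point. On a chart
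$Y\to\spec\bC[Q]$, it is the pull-back of the intersection complex of
$\spec\bC[Q]$.
On $\spec\bC[Q]$ we have $R\tau_*\bQ=Rj_*\bQ$, where $j$ is the inclusion of
the torus. Pulling back the adjunction morphism gives a natural morphism
\begin{equation}
\label{I to log}
\cI_Y\longrightarrow R\tau_*\bQ_{Y^{\log}}.
\end{equation}
For a model, $\cI_\cA$ is the intersection complex of $\cA$, and
$\cI_X=a^*(\cI_\cA|_{\cA_0})$.
\end{para}

\begin{para}
\label{exactification}
For any model there is a projective toric modification $\pi:B'\to B$ such that
the fs base change $t':\cA'\to B'$ is exact. Indeed, $\cA$ is covered by
finitely many toric charts. Subdivide the cone of $B$ by hyperplanes so that
the image of every cone of every chart is a union of cones. After base change
every cone maps onto a cone, which implies exactness.
We set $B'_0=\pi^{-1}(0)$, and write $f':X'\to B'_0$ for the fs base change
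of $f$.

We have $(B'_0)^{\log}=T_c\times E$. The moment map identifies $E$ with the
union of the bounded faces of a polyhedron having a vertex, so $E$ is
contractible. For the same reason the fibers of $X'^{\log}\to X^{\log}$ and of
$\cA'^{\log}\to\cA^{\log}$ are contractible (cf.\ \cite[\S5]{KjN}).
\end{para}

\begin{thm}[Nakayama--Ogus {\cite[3.5, 5.1]{NO}}]
\label{rounding}
Let $h:Y\to S$ be an exact log smooth morphism of fs log analytic spaces.
Locally on $Y^{\log}$, the map $h^{\log}$ is the projection from the product
of an open subset of $S^{\log}$ with a topological manifold with boundary.
The boundary consists of the points over which $h$ is not vertical.
If $h$ is proper and separated, $h^{\log}$ is a topological fiber bundle.
\end{thm}

\section{Construction of $\cK(f)$}
\label{construction}

\begin{para}
A cocharacter $\lambda$ of $T$ is called {\itshape interior} if
$\lambda(s)\to0$ in $B$ as $s\to0$. We fix an interior $\lambda$.
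The morphism $B\times\bA^1\to B$, $(u,s)\mapsto\lambda(s)u$, sends
$B\times\{0\}$ to $0$. For a model $\cA$ we set
\[
\mathcal W=\{(x,u,s)\in\cA\times B\times\bA^1\mid t(x)=\lambda(s)u\}.
\]
Over $s\ne0$ this is $\cA\times\mathbb G_m$, with projection $\pr$ to $\cA$.
The fiber over $s=0$ is $\cA_0\times B$.
\end{para}

\begin{defn}
For a constructible complex $K$ on $\cA$ we set
\[
\Sp_X(K)=(a\times\id)^*\psi_s(\pr^*K),\qquad
\cF(K)=Rp_*\Sp_X(K),
\]
where $p:X\times B\to B$ is the projection. We define
\[
\cK(f)=\cF(\cI_\cA).
\]
\end{defn}

Every model is smooth over $\mathcal Tor_B$, and nearby cycles commute with
smooth pull-back. Hence $\cK(f)$ does not depend on the model.

\begin{para}
\label{N}
The monodromy of $\psi_s$ acts on $\Sp_X(K)$ and on $\cF(K)$. We denote the
logarithm of its unipotent part by $N$.
The action
\[
(x,u,s)\longmapsto(x,\lambda(c)^{-1}u,cs),\qquad c\in\bC^*,
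\]
preserves $\pr^*K$. Consequently, turning $s$ once around $0$ has the same
effect as moving $u$ once along the loop $\lambda(e^{i\theta})u$.
On a cohomology sheaf of $\cF(K)$ which is locally constant along an orbit,
$N$ is therefore the logarithm $N_\lambda$ of the unipotent part of the
monodromy along that loop.
\end{para}

\section{Proper case}
\label{proper case}

In this section $X$ is proper and $\cA$ is any model.

\begin{lem}
\label{key lemma}
Let $L$ be a local system on $\cA^\circ$. Then $\cF(j_!L)$ vanishes on
$B\setminus T$, and has locally constant cohomology sheaves on $T$.
If $t$ is vertical, then
$\cF(j_!\bQ)|_T\simeq\arg^*Rf^{\log}_*\bQ$.
\end{lem}
\begin{proof}
Choose $\pi:B'\to B$ as in \ref{exactification}. All the spaces and morphisms
of complexes formed below from $\cA$ commute with strict smooth base change.
They are to be understood on a smooth hypercover of $\cA$, so we argue as if
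$\cA$ were a scheme.

{\itshape Step 1: a cover of the real part of $\mathcal W$.}
For a space with a map $s$ to $\bR_{\ge0}$, write $\Psi=\iota^*R\kappa_*$,
where $\kappa$ and $\iota$ are the inclusions of $\{s>0\}$ and $\{s=0\}$.
The functor $\Psi$ commutes with proper direct images. The nearby cycles of a
constructible complex on $\mathcal W$ are obtained by restricting to the part
$\mathcal W_{\ge0}$ over $\bR_{\ge0}$ and applying $\Psi$.

For $s\ge0$, let $\lambda(s)$ act on $B^{\log}=T_c\times B_{\ge0}$ through the
second factor. Set
\begin{align*}
G&=\{(b',b,s)\in B'^{\log}\times B^{\log}\times\bR_{\ge0}
\mid\pi^{\log}(b')=\lambda(s)b\},\\
W'&=\cA'^{\log}\times_{B'^{\log}}G .
\end{align*}
The natural maps $G\to B^{\log}\times\bR_{\ge0}$ and
$W'\to\mathcal W_{\ge0}$ are proper. Over $s>0$ we have
\[
G_{>0}=B'^{\log}\times\bR_{>0},\qquad W'_{>0}=\cA'^{\log}\times\bR_{>0},
\]
and over $s=0$ we have
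\[
G_0=T_c\times E\times B_{\ge0},\qquad W'_0=(\cA'_0)^{\log}\times B_{\ge0}.
\]

{\itshape Step 2: nearby cycles on $W'$.}
The space $\cA'^{\log}$ is a manifold with boundary whose interior is
$\cA^\circ$. So $L$ extends to a local system on it. Let $L_v$ be the
restriction of this extension to the open set where $t'$ is vertical, extended
by zero. Let $C$ be the constant sheaf on $T\times\bR_{>0}$, extended by zero
to $G_{>0}$.

The set $\cA^\circ$ is the intersection of the vertical locus with
$t'^{-1}(T)$. Hence $L_v\otimes C$ on $W'_{>0}$ is the extension by zero of
$L$ from $\cA^\circ\times\bR_{>0}$; here and below we omit pull-backs from the
notation. Its direct image on $\mathcal W_{>0}$ is $\pr^*j_!L$.

By Theorem \ref{rounding}, $W'\to G$ is locally a projection whose fiber is a
ball or a half-ball. In such a product, $L_v$ is the pull-back from the fiber
of a constant sheaf on the interior, extended by zero. That sheaf is the
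kernel of the restriction from a constant sheaf on the fiber to a constant
sheaf on its boundary. Since $\Psi$ commutes with pull-back along a projection
whose fiber is a manifold with boundary, the natural morphism
\[
L_v\otimes\Psi(C)\longrightarrow\Psi(L_v\otimes C)
\]
is an isomorphism on $W'_0$. By proper base change,
\begin{equation}
\label{formula for Sp}
\Sp_X(j_!L)\simeq R\rho_*\bigl(L_v\otimes\Psi(C)\bigr),\qquad
\rho:X'^{\log}\times B_{\ge0}\longrightarrow X\times B .
\end{equation}

{\itshape Step 3: the direct image.}
Factor $p\rho$ as
\[
X'^{\log}\times B_{\ge0}\longrightarrow G_0
\overset{e}{\longrightarrow}B^{\log}\overset{\tau}{\longrightarrow}B .
\]
The direct image of $L_v\otimes\Psi(C)$ on $G_0$ is
$Rf'^{\log}_*L_v\otimes\Psi(C)$. Since $X$ is proper, $f'^{\log}$ is a fiber
bundle whose fibers are compact manifolds with boundary. Its local
trivializations preserve the boundary. Thus $Rf'^{\log}_*L_v$ has locally
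constant cohomology sheaves of finite rank on $T_c\times E$. As $E$ is
contractible, it is the pull-back of its direct image $\cL$ on $T_c$.

The functor $\Psi$ commutes with the proper map
$G\to B^{\log}\times\bR_{\ge0}$. The direct image of $C$ under this map is the
constant sheaf on $T\times\bR_{>0}$, extended by zero. Hence
$Re_*\Psi(C)=\bQ_T$, the constant sheaf on $T$ extended by zero to $B^{\log}$.
The projection formula now gives
\[
\cF(j_!L)\simeq R\tau_*(\cL\otimes\bQ_T).
\]
The right hand side is $\arg^*\cL$ extended by zero from $T$ to $B$.
If $t$ is vertical and $L=\bQ$, then $L_v=\bQ$. In that case
$\cL=Rf^{\log}_*\bQ$, because $X'^{\log}\to X^{\log}$ is proper with
contractible fibers.
\end{proof}

\begin{prop}
\label{base change}
Let $K$ be a complex on $\cA$ whose cohomology sheaves are local systems on
the strata, and let $Z\subset B$ be a closed union of orbits.
\begin{itemize}
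\item[{\rm(1)}] $\cF(K)$ is constructible with respect to the orbits.
\item[{\rm(2)}] If $K$ is supported on $t^{-1}(Z)$, then $\cF(K)$ is supported
on $Z$. If $K$ vanishes on $t^{-1}(Z)$, then $\cF(K)$ vanishes on $Z$.
\item[{\rm(3)}] Restriction to $\{u=0\}\subset\mathcal W$ gives an isomorphism
$\cF(K)_0\simeq R\Gamma(X,a^*(K|_{\cA_0}))$.
\end{itemize}
\end{prop}
\begin{proof}
The complex $K$ is an iterated extension of shifts of local systems on strata,
extended by zero. Let $K_1$ be one of these, on a stratum over $O$.
Then $K_1$ is the direct image of a sheaf $j_!L$ under the finite morphism
$\cA_1\to\cA$ of \ref{strata}. The cocharacter $\lambda$ induces an interior
cocharacter for $\overline O$, and nearby cycles commute with finite direct
images. So $\cF(K_1)$ is the complex $\cF(j_!L)$ on $\overline O$ formed from
$X_1\to s_F$. By Lemma \ref{key lemma}, it is locally constant on $O$ and zero
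elsewhere. This proves (1) and (2).

By (2) with $Z=\{0\}$, the morphism $\cF(K)\to\cF(K|_{\cA_0})$ is an
isomorphism on the stalks at $0$. The complex $\pr^*(K|_{\cA_0})$ lives on
$\{u=0\}=\cA_0\times\bA^1$ and is constant in $s$. Its nearby cycles are
$K|_{\cA_0}$, placed on $\cA_0\times\{0\}$. This proves (3).
\end{proof}

\begin{prop}
\label{comparison}
We have $\cK(f)_0\simeq R\Gamma(X,\cI_X)$.
If $f$ is vertical, then $\cK(f)|_T\simeq\arg^*Rf^{\log}_*\bQ$, and the
generization map $\coh^q(\cK(f)_0)\to\coh^0(T,\mathcal H^q\cK(f))$ is the
composite
\begin{equation}
\label{sp}
\coh^q(X,\cI_X)\longrightarrow\coh^q(X^{\log},\bQ)\longrightarrow
\coh^0(T_c,R^qf^{\log}_*\bQ)
\end{equation}
of the map induced by \eqref{I to log} and the edge map.
\end{prop}
\begin{proof}
The first assertion is Proposition \ref{base change} (3).
Suppose that $f$ is vertical, and use the canonical model. The cones of
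$j_!\bQ\to\cI_\cA\to Rj_*\bQ$ are supported over $B\setminus T$. So the three
complexes have the same image under $\cF$ over $T$, and Lemma \ref{key lemma}
gives the second assertion.

For the last assertion we may replace $\cI_\cA$ by $J=Rj_*\bQ$, by naturality.
The complex $\pr^*J$ on $\mathcal W_{>0}$ is the direct image of the constant
sheaf on $W'_{>0}$. Hence the unit $\bQ_{W'_0}\to\Psi(\bQ)$ induces
\[
\sigma:R(p\rho)_*\bQ\longrightarrow\cF(J).
\]
Over $T$, the morphism $\sigma$ is the isomorphism constructed in Step 3
above. The part of $W'$ over $u=0$ is the product
$(\cA'_0)^{\log}\times\bR_{\ge0}$. So at $0$, the composite of $\sigma$ with
the isomorphism of Proposition \ref{base change} (3) is the identity of
$R\Gamma(X'^{\log},\bQ)=R\Gamma(X^{\log},\bQ)$.
Thus $\sigma$ identifies the generization maps of the two complexes.
For $R(p\rho)_*\bQ$, that map restricts a class on $X^{\log}$ to the fibers of
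$f^{\log}$, and so it is the edge map.
\end{proof}

\section{Projective case}
\label{projective case}

In this section $X$ is projective, $\ell$ is an ample class on $X$, and $\cA$
is the canonical model.

\begin{para}
A mixed Hodge module on $\cA$ is called {\itshape toric} if it is the shifted
pull-back of a mixed Hodge module on $\cB$.
Proposition \ref{base change} applies to its underlying complex.
The basic example is $\cI_\cA[k]$, which is pure of weight $k$.

The functor $M\mapsto\Sp_X(M)[n]$ is a composite of shifted smooth pull-backs
and perverse nearby cycles. It is therefore an exact functor to mixed Hodge
modules on $X\times B$, equipped with $N$. We set
\[
\cF^r(M)=\coh^rp_*\bigl(\Sp_X(M)[n]\bigr).
\]
These are mixed Hodge modules on $B$ with a morphism $N$. A short exact
sequence of modules $M$ gives a long exact sequence of the $\cF^r(M)$.
\end{para}

\begin{prop}
\label{pure}
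Let $M$ be toric and pure of weight $w$. Then $\cF^r(M)$ is a polarizable
Lefschetz module of center $w+n+r$, and
$\ell^r:\cF^{-r}(M)\to\cF^r(M)(r)$ is an isomorphism for $r\ge0$.
\end{prop}
\begin{proof}
We first check that $M$ has a polarization on the stack, and not only on its
charts. The decomposition by strict support is canonical, so a pure Hodge
module on $\cB$ is a sum of intermediate extensions from the points of $\cB$.
At a point it is given by a polarizable Hodge structure with an action of the
finite group of components of the stabilizer. We average a polarization over
this group and take the intermediate extension.

The module $\pr^*M[1]$ is then polarized of weight $w+1$. By the definition of
polarized Hodge modules \cite[5.1.6, 5.2.10]{SaitoMHP}, its nearby cycles form
a polarized Lefschetz module of center $w$ on each chart. The pairing on the
nearby cycles is canonical and compatible with smooth pull-back, so it
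descends. Thus $\Sp_X(M)[n]$ is a polarized Lefschetz module of center $w+n$
on $X\times B$. Now apply Proposition \ref{Saito}.
\end{proof}

\begin{prop}
\label{mixed}
If $M$ is toric with weights $\le w$, then $\cF^r(M)$ has center at most
$w+n+r$.
\end{prop}
\begin{proof}
The weight filtration of $M$ gives a spectral sequence
\[
E_1^{-i,r+i}=\cF^r(\gr^W_iM)\Longrightarrow\cF^r(M),
\]
compatible with $N$. By Proposition \ref{pure}, $E_1^{-i,r+i}$ is Lefschetz of
center $i+n+r$. The differential $d_m$ replaces $(i,r)$ by $(i-m,r+1)$, and so
it lowers the center by $m-1$. By Lemma \ref{linear algebra} (2),
$E_2^{-i,r+i}$ is Lefschetz of center $i+n+r$, and $d_m=0$ for $m\ge2$.
Only indices $i\le w$ occur. We conclude by Lemma \ref{linear algebra} (1).
\end{proof}

\begin{prop}
\label{splitting}
Let $M=\cI_\cA[k]$. For every $r$, the module $\cF^r(M)$ satisfies the
hypotheses of Lemma \ref{supports}.
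\end{prop}
\begin{proof}
Constructibility is Proposition \ref{base change} (1).
Let $g$ be a monomial and $Z=\{g=0\}$. Let $M_!$ be the extension by zero of
the restriction of $M$ to $\cA\setminus t^{-1}(Z)$. This open immersion is
affine and comes from $\cB$, so $M_!$ is a toric mixed Hodge module.
It has weights $\le k$, and its quotient of weight $k$ is the intermediate
extension $M$. Hence there is an exact sequence
\[
0\longrightarrow R\longrightarrow M_!\longrightarrow M\longrightarrow0,
\]
where $R$ is toric, is supported on $t^{-1}(Z)$, and has weights $\le k-1$.
It gives an exact sequence
\[
\cF^r(M_!)\longrightarrow\cF^r(M)\longrightarrow\cF^{r+1}(R).
\]
Let $M'$ be the image of the first morphism.

By Proposition \ref{base change} (2), the complex $\cF(M_!)$ vanishes on $Z$.
Extension by zero from $B\setminus Z$ is exact for the perverse $t$-structure.
So $\cF^r(M_!)$ is an extension by zero from $B\setminus Z$, and it has no
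non-zero quotient supported on $Z$. The same is then true of $M'$.

The quotient $\cF^r(M)/M'$ is contained in $\cF^{r+1}(R)$. It is supported on
$Z$ by Proposition \ref{base change} (2). By Proposition \ref{mixed} it has
center at most
\[
(k-1)+n+(r+1)=k+n+r .
\]
This is the center of the polarizable Lefschetz module $\cF^r(M)$.
By Lemma \ref{linear algebra} (3), $M'$ is self-dual up to a twist, and
$\cF^r(M)=M'\oplus M'^\perp$. By self-duality, $M'$ has no non-zero subobject
supported on $Z$. Finally $M'^\perp\simeq\cF^r(M)/M'$ is supported on $Z$.
\end{proof}

\section{Main result}
\label{main result}

\begin{thm}
\label{main}
Let $P$ be a sharp fs monoid of rank $k$, and let $f:X\to s_P$ be a projective
log smooth morphism of fs log schemes, of relative dimension $n$.
Fix an ample class $\ell$ and an interior cocharacter $\lambda$.
\begin{itemize}
\item[{\rm(1)}]
We have $\cK(f)_0\simeq R\Gamma(X,\cI_X)$. If $f$ is vertical, then
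$\cK(f)|_T\simeq\arg^*Rf^{\log}_*\bQ$.
\item[{\rm(2)}]
There are admissible variations of mixed Hodge structure $V_O^q$ on the orbits
$O\subset B$, and an isomorphism
\[
\cK(f)\simeq\bigoplus_{O,q}\IC(V_O^q)[-q]
\]
in the derived category of mixed Hodge modules on $B$. In particular
\begin{equation}
\label{stalk formula}
\coh^m(X,\cI_X)\simeq\bigoplus_O\bigoplus_p\IH^p(V_O^{m-p}).
\end{equation}
\item[{\rm(3)}]
If $O$ has codimension $c$, then
$\ell^j:V_O^{n+c-j}\to V_O^{n+c+j}(j)$ is an isomorphism for all $j\ge0$.
\item[{\rm(4)}]
The weight filtration of $V_O^q$ is the monodromy weight filtration of
$N_\lambda$ centered at $q$.
\end{itemize}
\end{thm}
\begin{proof}
Assertion (1) is Proposition \ref{comparison}.

Let $M=\cI_\cA[k]$ on the canonical model. The cohomology modules of
$\cK(f)[n+k]$ are the $\cF^r(M)$. They satisfy hard Lefschetz by
Proposition \ref{pure}. Deligne's criterion \cite{Deligne} gives
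\[
\cK(f)[n+k]\simeq\bigoplus_r\cF^r(M)[-r].
\]
By Proposition \ref{splitting} and Lemma \ref{supports}, we can write
\[
\cF^r(M)=\bigoplus_O\IC\bigl(V_O^{n+c(O)+r}\bigr)[\dim O],
\qquad c(O)=k-\dim O .
\]
This defines the $V_O^q$ and proves (2).

There are no non-zero morphisms between summands belonging to different
orbits. So $\ell$ and $N$ preserve the decomposition by orbits, and (3)
follows from Proposition \ref{pure}. By the same proposition the summand of
$\cF^r(M)$ belonging to $O$ is Lefschetz of center $k+n+r$. Passing from a
smooth Hodge module on $O$ to a variation lowers weights by $\dim O$. Thus
$V_O^q$ has center $q$. Since $N=N_\lambda$ by \ref{N}, this proves (4).
\end{proof}

\begin{cor}[Local invariant cycle theorem]
\label{invariant cycles}
Let $f:X\to S$ be a projective vertical log smooth morphism of fs log schemes
over $\bC$. For every $q$, the natural morphism
\[
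R^qf_*\cI_X\longrightarrow\tau_*R^qf^{\log}_*\bQ
\]
is surjective.
\end{cor}
\begin{proof}
Both sides commute with strict base change. So we may assume that $S=s_P$ and
that $X$ is connected. The morphism is then \eqref{sp}.
By Theorem \ref{main}, $\IC(V_T^q)[-q]$ is a direct summand of $\cK(f)$, with
$V_T^q=\mathcal H^q\cK(f)|_T$. The generization map identifies $\IH^0(V_T^q)$
with $\coh^0(T,V_T^q)$. Hence the generization map of $\cK(f)$ is surjective,
and we conclude by Proposition \ref{comparison}.
\end{proof}

For semistable $f$, the next statement is contained in
\cite{Fujisawa,Fujisawa2}.

\begin{cor}
In Theorem \ref{main}, suppose that $f$ is vertical, and let $H$ be a stalk of
$R^qf^{\log}_*\bQ$. Then the monodromy weight filtration $W(N_\mu)$ on $H$ is
the same for all interior cocharacters $\mu$.
\end{cor}
\begin{proof}
Let $W$ be the weight filtration of $V_T^q$. It is $W(N_\lambda)$ up to a
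shift. A polarized variation of Hodge structure on $\mathbb G_m$ has constant
period map, so $N_\mu$ acts as zero on $\gr^WH$. By admissibility along $\mu$,
the relative monodromy filtration exists. It must then equal $W$, and so
$N_\mu\in W_{-2}\End(H)$.

Let $G\subset{\rm GL}(H)$ be the stabilizer of $W$. By the representation
theory of $\mathfrak{sl}_2$, the orbit $G\cdot N_\lambda$ is open and dense in
$W_{-2}\End(H)$, and $G$ contains the centralizer of $N_\lambda$.
Thus $N_\mu$ lies in the closure of the conjugacy class of $N_\lambda$.
Exchanging $\lambda$ and $\mu$, we see that the two are conjugate.
Their centralizers then have the same dimension, so
$\dim G\cdot N_\mu\ge\dim G\cdot N_\lambda$. Hence $N_\mu$ lies in the open
orbit, and $W(N_\mu)=W(N_\lambda)$.
\end{proof}

\begin{para}
Let $P=\bN^k$. We call $f$ {\itshape semistable} if \'etale locally it is the
central fiber of a morphism $\bA^{n+k}\to\bA^k$ whose components are products
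of coordinates over disjoint non-empty sets of indices.
Then $f$ is vertical, the canonical model is smooth and flat over $B$, and
$\cI_X=\bQ_X$. For a local system $V$ with unipotent monodromy on an orbit,
$\IH^*(V)$ is the cohomology of the complex
\[
V\longrightarrow\bigoplus_iN_iV\longrightarrow
\bigoplus_{i<j}N_iN_jV\longrightarrow\cdots
\]
of \cite{CKS,KK}.
\end{para}

\begin{cor}[Clemens--Schmid sequence in several variables]
\label{CS}
Let $f:X\to s_{\bN^k}$ be projective and semistable of relative dimension $n$.
For every $m$ there is an exact sequence of mixed Hodge structures
\[
\coh_{2n+2k-m}(X)(-n-k)\overset{\alpha}{\longrightarrow}\coh^m(X)
\longrightarrow\bigoplus_{O\ne\{0\}}\bigoplus_p\IH^p(V_O^{m-p})
\longrightarrow0,
\]
in which the surjection is split. The image of $\alpha$ is pure of weight $m$,
and these images satisfy hard Lefschetz with respect to the middle degree
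$n+k$. In particular, $\IH^p$ of the limit cohomology in degree $q$ is a
direct summand of $\coh^{p+q}(X)$.
\end{cor}
\begin{proof}
Let $i$ be the inclusion of $0$ in $B$. We first check that
$i^*\cK(f)\simeq R\Gamma(X,\bQ)$ respects mixed Hodge structures.
Let $M=\bQ_\cA[k]$. Its restriction to $\cA_0$ is represented by the \v Cech
complex
\[
\cdots\longrightarrow\bigoplus_{h<l}M_{!,hl}\longrightarrow
\bigoplus_hM_{!,h}\longrightarrow M,
\]
where $M_{!,I}$ is the extension by zero from $\{\prod_{h\in I}t_h\ne0\}$.
This is a complex of mixed Hodge modules. Since $\cA_0$ is a local complete
intersection, its only cohomology module is the constant Hodge module of
$\cA_0$. Applying the exact functor $\Sp_X[n]$, we see that the morphism in
Proposition \ref{base change} (3) comes from a morphism of complexes of mixed
Hodge modules.

The module $\Sp_X(M)[n]$ is self-dual and $p$ is proper. Hence
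\[
\coh^m(i^!\cK(f))\simeq\coh_{2n+2k-m}(X)(-n-k).
\]
Let $\alpha$ be induced by $i^!\to i^*$. If $d=\dim O>0$, then $i^*\IC(V_O^q)$
has cohomology in degrees $<d$, and $i^!\IC(V_O^q)$ has cohomology in degrees
$>d$. So $\alpha$ vanishes on the corresponding summands in
Theorem \ref{main} (2). It is the identity on the summands with $O=\{0\}$.
Its image is therefore $V_{\{0\}}^m$, and the sequence follows from
\eqref{stalk formula}. On the point $0$ we have $N_\lambda=0$. The remaining
assertions follow from Theorem \ref{main} (3) and (4).
\end{proof}

\begin{exa}
The constant sheaf cannot replace $\cI_X$ in \eqref{stalk formula}.
Let $X$ be a nodal cubic, with the log structure over $s_{\bN^2}$ given at the
node by $xy=t_1t_2$ (cf.\ \cite[Example 10.4]{KL}).
On the limit cohomology in degree one, $N_1=N_2$ has rank one. So $\IH^1$ has
dimension one. Together with the limit cohomology in degree two, it
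contributes two dimensions to \eqref{stalk formula} for $m=2$.
We have $\dim\coh^2(X,\bQ)=1$. The second class comes from the stalk
$\mathcal H^2\cI_X=\bQ$ at the node.
\end{exa}

Because exactness was not assumed, toric local models can be replaced by
arbitrary equivariant ones. Note that the definition of $\cF$ in
Section \ref{construction} does not use log structures.

\begin{cor}
\label{general models}
Let $\cB\to[B/T]$ be a dominant morphism from an integral algebraic stack, with
arbitrary singularities. Set $\cA=\cB\times_{[B/T]}B$, and let $\IC_\cA$ be
its intersection complex. Let $X$ be a projective scheme with a smooth
morphism $a:X\to\cA_0$. Then $\cF(\IC_\cA)$ is a direct sum of shifted
intersection complexes of local systems on the orbits of $B$. Its stalk at $0$
is $R\Gamma(X,a^*(\IC_\cA|_{\cA_0}))$.
\end{cor}
\begin{proof}
Resolution of singularities is functorial for smooth morphisms \cite{W}.
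So there is a projective resolution $\widetilde\cB\to\cB$ on which the
preimage of the toric boundary is a normal crossing divisor.
With the log structure of this divisor, $\widetilde\cB$ is log smooth over
$\bC$. It is then log smooth over $[B/T]$, because the latter is log \'etale
over $\bC$. Let $h:\widetilde\cA\to\cA$ be the base change. It is a model of
the projective log smooth morphism
\[
\widetilde f:\widetilde X=X\times_{\cA_0}\widetilde\cA_0\longrightarrow s_P .
\]
Relative hard Lefschetz for $h$ can be checked on charts, and the
decomposition by supports is canonical. With Deligne's criterion, this shows
that $\IC_\cA$ is a direct summand of $Rh_*\bQ$.
Nearby cycles commute with proper direct images, so
$\cF(Rh_*\bQ)=\cK(\widetilde f)$. Both assertions hold for this complex, by
Theorem \ref{main} and Proposition \ref{base change} (3). They pass to direct
summands, by the Krull--Schmidt property and by naturality respectively.
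\end{proof}

\begin{thebibliography}{99}

\bibitem{Achar}
P.~Achar, \emph{Equivariant mixed Hodge modules}, lecture notes, 2013.

\bibitem{BBD}
A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers},
Ast\'erisque \textbf{100} (1982).

\bibitem{CK}
E.~Cattani and A.~Kaplan, \emph{Polarized mixed Hodge structures and the local
monodromy of a variation of Hodge structure}, Invent. Math. \textbf{67} (1982).

\bibitem{CKS}
E.~Cattani, A.~Kaplan and W.~Schmid, \emph{$L^2$ and intersection cohomologies
for a polarizable variation of Hodge structure}, Invent. Math. \textbf{87}
(1987).

\bibitem{Clemens}
C.~H.~Clemens, \emph{Degeneration of K\"ahler manifolds}, Duke Math. J.
\textbf{44} (1977).

\bibitem{dCM}
M.~A.~de Cataldo and L.~Migliorini, \emph{The Hodge theory of algebraic maps},
Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem{Deligne}
P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de
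d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35}
(1968).

\bibitem{Fujisawa}
T.~Fujisawa, \emph{Limits of Hodge structures in several variables, II},
arXiv:1506.02271.

\bibitem{Fujisawa2}
T.~Fujisawa, \emph{Limiting mixed Hodge structures on the relative log de Rham
cohomology groups of a projective semistable log smooth degeneration},
arXiv:2011.00926.

\bibitem{FN1}
T.~Fujisawa and C.~Nakayama, \emph{Geometric polarized log Hodge structures
with a base of log rank one}, arXiv:1811.08254.

\bibitem{FN2}
T.~Fujisawa and C.~Nakayama, \emph{Geometric polarized log Hodge structures
for semistable families}, arXiv:2307.03961.

\bibitem{GG}
M.~Green and P.~Griffiths, \emph{Deformation theory and limiting mixed Hodge
structures}, in: Recent advances in Hodge theory, London Math. Soc. Lecture
Note Ser. \textbf{427}, 2016.

\bibitem{GN}
F.~Guill\'en and V.~Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles
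invariants}, Duke Math. J. \textbf{61} (1990).

\bibitem{KjN}
T.~Kajiwara and C.~Nakayama, \emph{Higher direct images of local systems in
log Betti cohomology}, J. Math. Sci. Univ. Tokyo \textbf{15} (2008).

\bibitem{KK}
M.~Kashiwara and T.~Kawai, \emph{The Poincar\'e lemma for variations of
polarized Hodge structure}, Publ. RIMS \textbf{23} (1987).

\bibitem{Kato}
K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in: Algebraic
analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{KN}
K.~Kato and C.~Nakayama, \emph{Log Betti cohomology, log \'etale cohomology,
and log de Rham cohomology of log schemes over $\bC$}, Kodai Math. J.
\textbf{22} (1999).

\bibitem{KL}
M.~Kerr and R.~Laza, \emph{Hodge theory of degenerations, (I): Consequences of
the decomposition theorem}, arXiv:1901.01896.

\bibitem{NO}
C.~Nakayama and A.~Ogus, \emph{Relative rounding in toric and logarithmic
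geometry}, Geom. Topol. \textbf{14} (2010).

\bibitem{Olsson}
M.~Olsson, \emph{Logarithmic geometry and algebraic stacks}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{36} (2003).

\bibitem{PP}
U.~Persson and H.~Pinkham, \emph{Some examples of nonsmoothable varieties with
normal crossings}, Duke Math. J. \textbf{50} (1983).

\bibitem{SaitoMHP}
M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS \textbf{24} (1988).

\bibitem{SaitoMHM}
M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS \textbf{26} (1990).

\bibitem{Schmid}
W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period
mapping}, Invent. Math. \textbf{22} (1973).

\bibitem{Steenbrink}
J.~H.~M.~Steenbrink, \emph{Logarithmic embeddings of varieties with normal
crossings and mixed Hodge structures}, Math. Ann. \textbf{301} (1995).

\bibitem{Tubach}
S.~Tubach, \emph{Mixed Hodge modules on stacks}, arXiv:2407.02256.

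\bibitem{Verdier}
J.-L.~Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee},
Ast\'erisque \textbf{101--102} (1983).

\bibitem{W}
J.~W{\l}odarczyk, \emph{Simple Hironaka resolution in characteristic zero},
J. Amer. Math. Soc. \textbf{18} (2005).

\end{thebibliography}

\end{document}
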